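\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\J}{\mathcal J}
\newcommand{\A}{\mathcal A}
\newcommand{\Hh}{\mathcal H}
\newcommand{\V}{\mathcal V}
\newcommand{\Z}{\mathcal Z}
\newcommand{\RR}{\mathcal R}
\newcommand{\LL}{\mathbb L}
\newcommand{\T}{\mathsf T}
\newcommand{\G}{\mathsf G}
\newcommand{\ka}{\mathfrak a}
\newcommand{\e}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\IP}[1]{\langle #1\rangle}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\ric}{\mathrm{ric}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\gk}{generalized K\"ahler}

\begin{document}

\title{Unobstructed deformations of\\ generalized K\"ahler--Ricci solitons}
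\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the deformations of a compact steady generalized K\"ahler--Ricci soliton, with fixed torsion class, are unobstructed, and we compute the tangent space to the local moduli space. The proof rests on a $\del\bar\del$-lemma for the two Lie algebroids of a soliton, which needs no assumption on the canonical bundles. We then find all solitons near the standard one on a compact simply connected Lie group, and answer a question of Brienza.
\end{abstract}

\section*{Introduction}

Generalized K\"ahler--Ricci solitons are the steady solitons of the flow introduced by Streets and Tian \cite{ST}. In physics they are the targets of $(2,2)$ sigma models which are conformally invariant at one loop. In geometry they take the place of Ricci-flat K\"ahler metrics when there is torsion. Compact non-K\"ahler examples include the even dimensional compact semisimple Lie groups and the diagonal Hopf surfaces. The four dimensional ones have been classified \cite{SU,ASU}, and dimension six is under active study \cite{Br}.

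Much less is known about how they vary in families. For Ricci-flat K\"ahler metrics, the theorem of Bogomolov, Tian and Todorov \cite{Bo,Ti,To} implies that the local moduli space is smooth. With torsion the evidence has pointed the other way. Lee \cite{Le} found obstructed deformations of the generalized Ricci soliton $S^3$. For pluriclosed threefolds with vanishing Bismut Ricci form there is an openness theorem on the K\"ahler quotient \cite{ALL}. Barbaro \cite{Ba} points out that a theorem on the manifold itself is missing and that obstruction spaces are to be expected, and he asks which deformations of a Bismut flat manifold carry solitons.

We solve the deformation problem in the \gk\ category, in all dimensions. If the class of the torsion is fixed, \emph{every infinitesimal deformation of a compact \gk--Ricci soliton is integrable}. The local moduli space, before dividing by automorphisms, is a manifold with tangent space
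$$H^2(L_1)^{\T}\oplus H^{1,1}(L_2)^{\T}$$
(Theorem \ref{main}). Here $L_1$ and $L_2$ are the Lie algebroids of the two generalized complex structures, and $\T$ is the torus generated by the canonical Killing fields of the soliton. Smoothness is what one would predict from Dixon's argument in conformal field theory \cite{Di}. We make no claim about pluriclosed solitons which are not \gk.Our starting point is an idea of Cavalcanti \cite{Ca}. A closed pure spinor identifies the differential algebra $\Gamma(\wedge^\bullet L_1^*)$ with the forms on the manifold, so Gualtieri's Hodge theory \cite{GuH} passes to a pair of derivations and makes that algebra formal. Closed pure spinors also underlie the unobstructedness and stability theorems of Li \cite{Li} and Goto \cite{Go1,Go2}; see also \cite{Ca2}. These are the closest earlier results, and our nonlinear arguments are modelled on them and on \cite{Ti,To}. However, the canonical metrics which they deform are the generalized Calabi--Yau metrics, and on a compact manifold these are K\"ahler \cite{AFSU}.

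To go further we twist the forms by the inverse of the canonical bundle $K$. A volume form determines an operator $D$ on the twisted forms for which the tautological section of $K\otimes K^{-1}$ is closed, so Cavalcanti's identification is always available. The price is that $D^2$ is not zero: it is the action of the modular field. Our main observation is that the soliton equation says exactly that the two modular fields are symmetries of the \gk\ structure. On their invariants the K\"ahler identities hold again. This gives formality and unobstructedness for each generalized complex structure, and it turns the soliton equation into the condition that two pure spinors be closed for fixed linear operators.

As an application we determine the solitons near the standard one on a compact simply connected Lie group, and decide which of them have vanishing Bismut Ricci forms. Brienza \cite{Br} asks whether the vanishing of one Bismut Ricci form of a \gk\ manifold forces the other to vanish. It does not, already on $S^3\times S^3$.

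\section{Differential bigraded algebras}

In this section we isolate the Hodge theory used in the rest of the paper. Throughout, $M$ is a compact connected oriented manifold.

Fix a volume form on $M$. Let $\A=\bigoplus_{p,q\ge0}\A^{p,q}$ be the space of sections of a Hermitian bundle of graded commutative bigraded algebras, in which different bidegrees are orthogonal. Let $\delta_+$ and $\delta_-$ be derivations of bidegrees $(1,0)$ and $(0,1)$ whose sum $\delta$ makes $\A$ into a first order elliptic complex. Put
$$\del=\delta_-^*-\delta_+^*,\qquad D=\delta+\del,\qquad \Delta_\pm=\{\delta_\pm,\delta_\pm^*\},\qquad \Delta=\{\delta,\delta^*\}.$$
We write $\Hh=\ker\Delta$, and $\G$ for the Green operator of $\Delta$.

\begin{definition}
The algebra $\A$ is \emph{admissible} if $D^2$ is a derivation of bidegree $(0,0)$. In that case we put $\A_0=\ker D^2$.
\end{definition}

\begin{lemma}\label{hodge}
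Let $\A$ be admissible.
\begin{enumerate}
\item We have $\{\delta_+,\delta_-^*\}=0$, $\Delta=\Delta_++\Delta_-$ and $D^2=\Delta_--\Delta_+$. The operators $\delta_\pm,\delta_\pm^*$ commute with $\Delta_+$ and $\Delta_-$ and vanish on $\Hh$. The space $\Hh$ is bigraded and lies in $\A_0$.
\item If $\alpha\in\A_0$ and $\delta_+\alpha=\delta_-\alpha=0$, then $\alpha$ is the sum of its harmonic part and $4\delta_+\delta_-\delta_-^*\delta_+^*\G^2\alpha$.
\item The differential algebra $(\A,\delta)$ is formal.
\end{enumerate}
\end{lemma}

\begin{proof}
From $\delta^2=0$ we get $\delta_\pm^2=\{\delta_+,\delta_-\}=0$, and hence
$$D^2=\{\delta_+,\delta_-^*\}-\{\delta_-,\delta_+^*\}+\Delta_--\Delta_+.$$
The first two terms have bidegrees $(1,-1)$ and $(-1,1)$, so they vanish. This gives 1. On $\A_0$ we have $\Delta_\pm=\frac12\Delta$. Thus, for $\alpha$ as in 2,
$$\delta_+\delta_-\delta_-^*\delta_+^*\alpha=\Delta_+\Delta_-\alpha=\tfrac14\Delta^2\alpha,$$
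which gives 2.

The subalgebra $\A_0$ contains $\Hh$ and is preserved by $\delta$, $\delta^*$ and $\G$, so its inclusion in $\A$ is a quasi-isomorphism. By 2, the derivations $\delta$ and $i(\delta_--\delta_+)$ satisfy the $dd^c$-lemma on $\A_0$. Formality follows from \cite[Section 6]{DGMS}.
\end{proof}

We will solve nonlinear equations by solving only some of their components. The next lemma will show that the remaining ones hold too. We write $\gamma_k$ for the part of $\gamma$ of total degree $k$, and $\|\cdot\|_1$ for the Sobolev norm with one derivative in $L^2$. We also write $\gamma=\gamma'+\gamma''$, where
$$\gamma'=\gamma^{1,0}+\gamma^{0,1}+\gamma^{2,1}+\gamma^{1,2}.$$

\begin{lemma}\label{estimate}
Let $\A$ be admissible. There is a constant $C$ such that, for all $\gamma\in D\A_0$:
\begin{enumerate}
\item if $\delta^*\gamma_3=0$, then $\|\gamma_3\|_1\le C\|\gamma_5\|_1$;
\item if $(D^*\gamma)^{1,1}=0$, then $\|\gamma'\|_1\le C\|\gamma''\|_1$.
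\end{enumerate}
\end{lemma}

\begin{proof}
We have $D\gamma=0$. Each component $\eta$ of $\gamma$ is orthogonal to $\Hh$ and satisfies $\Delta\eta=2\Delta_\pm\eta$. By ellipticity, $\|\eta\|_1$ is bounded by a constant times the $L^2$ norm of any one of the pairs $(\delta\eta,\delta^*\eta)$, $(\delta_+\eta,\delta_+^*\eta)$ and $(\delta_-\eta,\delta_-^*\eta)$. Part 1 now follows from $\delta\gamma_3=-\del\gamma_5$.

For part 2, note that $D-D^*=2(\delta_+-\delta_+^*)$ and $D+D^*=2(\delta_-+\delta_-^*)$. So the hypothesis gives
$$\delta_+\gamma^{0,1}=\delta_+^*\gamma^{2,1},\qquad \delta_-\gamma^{1,0}=-\delta_-^*\gamma^{1,2}.$$
In each equation the two sides are orthogonal, so all four terms vanish. Since $\delta_+^*\gamma^{0,1}$ and $\delta_-^*\gamma^{1,0}$ vanish for degree reasons, $\gamma^{0,1}=\gamma^{1,0}=0$. Finally $D\gamma=0$ gives
$$\delta_+\gamma^{2,1}=-(D\gamma'')^{3,1},\qquad \delta_-\gamma^{1,2}=-(D\gamma'')^{1,3},$$
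which bounds the other two components.
\end{proof}

\section{Generalized complex structures and modular symmetries}

In this section we attach an operator $D$ to a generalized complex structure with a volume form. Our reference for the background is \cite{GuC}.

Let $\dim M=2n$, let $H$ be a closed real 3-form and put $d_H=d-H\wedge$. The bundle $E=T\oplus T^*$ has the pairing $\IP{X+\xi,X+\xi}=\xi(X)$ and acts on forms by $(X+\xi)\cdot\varphi=i_X\varphi+\xi\wedge\varphi$. A section $v=X+\xi$ defines
$$\LL_v=\{d_H,v\cdot\}=\mathcal L_X+(d\xi-i_XH)\wedge,$$
and the Dorfman bracket is given by $[v,w]\cdot=[\LL_v,w\cdot]$. The Mukai pairing $(\varphi,\psi)$ is the top degree part of $\varphi^\top\wedge\psi$, where $\top$ reverses the order of the factors. It satisfies
\begin{equation}\label{mukai}
(v\cdot\varphi,\psi)=(\varphi,v\cdot\psi),\qquad \int(d_H\varphi,\psi)=-\int(\varphi,d_H\psi).
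\end{equation}
We regard $\wedge^2E$ as part of the Clifford algebra. For real $c\in\wedge^2E$, the element $e^c$ preserves the Mukai pairing and acts orthogonally on $E$ by conjugation.

A \emph{symmetry} is an operator $e^B\wedge F^*$ which commutes with $d_H$, where $F$ is a diffeomorphism and $B$ a real 2-form. It acts on $E$ by conjugation and on volume forms by $F^*$. It is \emph{inner} if it is obtained by integrating a path $\LL_{v_t}$ with $v_t$ real.

Let $\J$ be a generalized complex structure with $i$-eigenbundle $L$. Its canonical bundle $K$ is the line of forms annihilated by $L$. The forms are graded by the subbundles $\wedge^k\overline L\cdot K$. Integrability means that $d_H$ changes this degree by $\pm1$ or, equivalently, that $d_H\rho\in E_\C\cdot\rho$ for a local generator $\rho$ of $K$. We identify $\overline L$ with $L^*$ by $2\IP{\cdot,\cdot}$. The Lie algebroid differential $\delta$ then makes $\A=\Gamma(\wedge^\bullet\overline L)$ into an elliptic complex, with cohomology $H^\bullet(L)$. The part of $d_H(\alpha\cdot\rho)$ of degree $|\alpha|+1$ is
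\begin{equation}\label{leibniz}
(\delta\alpha)\cdot\rho+(-1)^{|\alpha|}\alpha\cdot d_H\rho.
\end{equation}

We will also need a fact which does not depend on integrability.

\begin{lemma}\label{four}
Let $\rho$ be a field of pure spinors and let $v$ be a section of $E_\C$. Any product of four sections annihilating $\rho$ annihilates $d_H\rho$ and $v\cdot\rho$.
\end{lemma}

\begin{proof}
A product of two such sections already annihilates $v\cdot\rho$. For $d_H\rho$, combine this with $l_2\cdot l_1\cdot d_H\rho=-[l_1,l_2]\cdot\rho$.
\end{proof}

\subsection{Twisted forms}

Fix a volume form $\mu$. A local section $\rho$ of $K$ is a \emph{unit} section if $|(\rho,\bar\rho)|=\mu$. Since the projection $E\to\overline L$ is a real isomorphism, there is a unique real local section $m$ of $E$ with
\begin{equation}\label{modular}
d_H\rho=i\,m\cdot\rho.
\end{equation}
Replacing $\rho$ by $e^{iu}\rho$ replaces $m$ by $m+du$. Hence $\kappa=\LL_m$ is a globally defined infinitesimal symmetry, and
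$$D(\varphi\otimes\rho^{-1})=(d_H\varphi-i\,m\cdot\varphi)\otimes\rho^{-1}$$
is a globally defined operator on forms with values in $K^{-1}$.

\begin{definition}
We call $\kappa$ the \emph{modular symmetry} of $(\J,\mu)$.
\end{definition}

This is the generalized complex version of the modular vector field; compare \cite{ELW,GuC,Go3}, and see \cite{CS} for operators like $D$ on Lie bialgebroids. Scaling $\mu$ by a constant changes nothing, and we identify volume forms which differ in this way.

The section $\mathbf 1=\rho\otimes\rho^{-1}$ is global and $D\mathbf 1=0$. Following \cite{Ca}, we use $\alpha\mapsto\alpha\cdot\mathbf 1$ to identify $\A$ with the twisted forms. Then $D$ has components of degrees $1$ and $-1$, and by \eqref{leibniz} the first is $\delta$.

In the trivialization given by $\rho$ we have $D^2=-i\LL_m-\IP{m,m}$. Applying this to $\rho$ gives $\LL_m\rho=i\IP{m,m}\rho$. Therefore $\kappa$ preserves $\J$ and $\mu$, and
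\begin{equation}\label{square}
D^2=-i\kappa\qquad\text{on }\A.
\end{equation}

The following remark will be used several times. Suppose that $\psi$ is a twisted pure spinor with $(\psi,\bar\psi)$ nowhere zero and $D\psi=0$. Locally $\psi=\rho'\otimes\rho^{-1}$, and $\rho'$ satisfies \eqref{modular} with the same $m$. This proves:

\begin{lemma}\label{closed}
Such a $\psi$ defines an integrable generalized complex structure. Its modular symmetry with respect to the volume form $|(\psi,\bar\psi)|$ is again $\kappa$.
\end{lemma}

\section{Generalized K\"ahler manifolds}

In this section we extend the formality theorem of \cite{Ca}, deduce an unobstructedness theorem, and show that both apply to solitons.

\begin{definition}
A \emph{\gk\ structure} is a pair of commuting generalized complex structures $\J_1,\J_2$ for which $\IP{-\J_1\J_2\,\cdot,\cdot}$ is positive definite.
\end{definition}

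Let $C_\pm$ be the subbundle of $E$ on which $\J_1=\pm\J_2$. The pairing is positive on $C_+$ and negative on $C_-$. With $\ell_\pm=L_1\cap (C_\pm)_\C$ we have $L_1=\ell_+\oplus\ell_-$ and $L_2=\ell_+\oplus\bar\ell_-$. So the two algebras are bigraded:
$$\A_1^{p,q}=\Gamma(\wedge^p\bar\ell_+\otimes\wedge^q\bar\ell_-),\qquad \A_2^{p,q}=\Gamma(\wedge^p\bar\ell_+\otimes\wedge^q\ell_-).$$
We fix one volume form $\mu$ for both structures and write $K_j$, $D_j$, $\kappa_j$, $\mathbf 1_j$ and $\Hh_j$ for the objects attached to $\J_j$. A form in $\A_1^{p,q}\cdot K_1$ has degree $p+q$ for $\J_1$ and degree $n+p-q$ for $\J_2$. The same holds with the indices exchanged.

The operator $D_1$ changes both degrees by $\pm1$, so its components have bidegrees $(\pm1,0)$ and $(0,\pm1)$. The two which raise the degree are the derivations $\delta_\pm$ into which $\delta$ splits.

To find the other two, consider the Hermitian form $Q(\varphi,\psi)=c_0\int(\varphi,\bar\psi)$ on twisted forms, where the constant $c_0$ makes $c_0(\rho,\bar\rho)=\mu$ for unit sections. By \eqref{mukai}, $D_1$ is skew-adjoint for $Q$. Also by \eqref{mukai}, $Q$ is the integral against $\mu$ of the Hermitian form on $\wedge^\bullet\overline L_1$ induced by $2\IP{v,\bar w}$. So $(-1)^qQ$ is positive definite on $\A_1^{p,q}$. For this inner product, skew-adjointness says that
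$$D_1=\delta_++\delta_--\delta_+^*+\delta_-^*,$$
which is the operator of Section 1. If $\kappa_1$ preserves $\J_2$, it acts as a derivation of bidegree $(0,0)$. So \eqref{square} and Lemma \ref{hodge} give:

\begin{theorem}\label{formal}
Let $(M,\J_1,\J_2)$ be a compact \gk\ manifold with a volume form for which $\kappa_1$ preserves $\J_2$. Then $\A_1$ is admissible. In particular it is formal, and $H^k(L_1)=\bigoplus_{p+q=k}H^{p,q}(L_1)$ with $H^{p,q}(L_1)\cong\Hh_1^{p,q}$.
\end{theorem}

If $K_1$ has a closed generator $\rho$, we can take $\mu=|(\rho,\bar\rho)|$. Then $\kappa_1=0$ and we recover the theorem of \cite{Ca}. In the same way, the next theorem extends that of \cite{Li}.

\begin{theorem}\label{btt}
Under the same hypothesis, for each small $h\in\Hh_1^2$ there is $\e=h+O(|h|^2)$ in $\A_1^2$, depending smoothly on $h$, such that
$$\delta^*\e=0,\qquad D_1e^{\e}=0.$$
It has harmonic part $h$, and it is invariant under every symmetry of $(\J_1,\J_2,\mu)$ which fixes $h$. In particular the Kuranishi space of $\J_1$ is a neighbourhood of the origin in $H^2(L_1)$.
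\end{theorem}

\begin{proof}
The implicit function theorem in $C^{2,\alpha}$ gives a unique small solution of
$$\e=h-\tfrac12\delta^*\G\del(\e\wedge\e).$$
It satisfies $\Delta\e+\frac12\delta^*\del(\e\wedge\e)=0$, which is elliptic for small $\e$, so it is smooth. Uniqueness gives the invariance. Since $\kappa_1h=0$, we get $\kappa_1\e=0$. As $\del^2=\{\del,\delta^*\}=0$, we also have $\delta^*\e=\del\e=0$.

Let $\gamma=D_1e^\e$. Then $\gamma_1=\del\e=0$, and $\gamma_3=\delta\e+\frac12\del(\e\wedge\e)$ satisfies $\delta^*\gamma_3=0$. By Lemma \ref{four}, $e^{-\e}\wedge\gamma$ has components only in degrees 1 and 3. Hence $\gamma=e^\e\wedge\gamma_3$. Lemma \ref{estimate} gives $\|\gamma_3\|_1\le C\|\e\wedge\gamma_3\|_1$, so $\gamma=0$ for small $h$.

The Kuranishi space of \cite{GuC} is the set of harmonic parts of the small integrable deformations $\e$ with $\delta^*\e=0$. So the last claim follows from Lemma \ref{closed}.
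\end{proof}

\subsection{Solitons}

We recall the bihermitian description from \cite{GuK}. After conjugating by a 2-form $b$, which changes $H$ within its class, we have $C_\pm=\{X^\pm=X\pm gX\}$ for a Riemannian metric $g$. Then $\J_1X^\pm=(I_\pm X)^\pm$ for two orthogonal almost complex structures $I_\pm$, and $\J_2$ is obtained by changing the sign of $I_-$.

Let $\nabla^\pm=\nabla\pm\frac12g^{-1}H$, where $\nabla$ is the Levi-Civita connection. The $C_\pm$ component of $[X^\mp,Y^\pm]$ is $(\nabla^\pm_XY)^\pm$. The structures $\J_1,\J_2$ are integrable if and only if
\begin{equation}\label{integrable}
\nabla^\pm I_\pm=0\quad\text{and}\quad H\text{ has type }(2,1)+(1,2)\text{ for }I_+\text{ and }I_-.
\end{equation}
In an orthonormal frame $X_a$, the Lee forms and the Bismut Ricci forms are given by
$$\theta_\pm(I_\pm Y)=\pm\tfrac12\sum H(X_a,I_\pm X_a,Y),\qquad \ric_\pm=\tfrac12\sum g(R^\pm(\cdot,\cdot)I_\pm X_a,X_a).$$
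Since $dH=0$, they are related to the Ricci tensors $\Ric^\pm$ of $\nabla^\pm$ by a formula of Ivanov and Papadopoulos \cite{IP} (see also \cite[Chapter 8]{GS}):
\begin{equation}\label{ip}
\ric_\pm(X,Y)=-\Ric^\pm(X,I_\pm Y)-(\nabla^\pm_X\theta_\pm)(I_\pm Y).
\end{equation}
Write $\mu=e^{-f}dV_g$ and put
$$\RR=\Ric^++\nabla^+df=\Ric-\tfrac14H^2+\nabla^2f-\tfrac12(d^*H+i_{\nabla f}H),$$
where $H^2(X,Y)=\sum H(X,X_a,X_b)H(Y,X_a,X_b)$. The transpose of $\RR$ is $\Ric^-+\nabla^-df$.

\begin{definition}
A \emph{\gk--Ricci soliton}, or simply a \emph{soliton}, is a \gk\ structure with a volume form for which $\RR=0$.
\end{definition}

Let $W_\pm=\theta_\pm^\sharp-\nabla f$. It is known that $I_\pm W_\pm$ are Killing fields on a soliton \cite{SU,ASU}, and there are formulae relating closed pure spinors to the Bismut Ricci forms \cite{AFSU}. We need the following version, which has a converse.

\begin{theorem}\label{soliton}
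A \gk\ structure with a volume form is a soliton if and only if $\kappa_1$ and $\kappa_2$ both preserve $\J_1$ and $\J_2$.
\end{theorem}

\begin{proof}
Write $a^\pm$ for the Clifford action of $X_a^\pm$, so that $gX_a\wedge=\frac12(a^+-a^-)$. The connection $\nabla^+\oplus\nabla^-$ on $C_+\oplus C_-$ lifts to the forms as
$$\widehat\nabla_{X_a}=\nabla_{X_a}-\tfrac18\sum_{b,c} H_{abc}(b^+c^++b^-c^-).$$
Substitute this in $d=\sum gX_a\wedge\nabla_{X_a}$, and subtract
$$H\wedge=\tfrac1{48}\sum H_{abc}(a^+-a^-)(b^+-b^-)(c^+-c^-).$$
The terms which involve both signs cancel, leaving
\begin{equation}\label{dirac}
d_H=\sum gX_a\wedge\widehat\nabla_{X_a}+\tfrac14(H^+-H^-),\qquad H^\pm=\tfrac16\sum H_{abc}\,a^\pm b^\pm c^\pm.
\end{equation}

Let $\rho$ be a local unit section of $K_1$. Then $X^\pm\cdot\rho=i(I_\pm X)^\pm\cdot\rho$, and so $X^\pm\cdot(I_\pm X)^\pm\cdot\rho=\mp i\rho$ when $|X|=1$. As $H$ has type $(2,1)+(1,2)$, only its trace contributes to $H^\pm\rho$, and we find
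$$H^\pm\rho=i(I_\pm\theta_\pm^\sharp)^\pm\cdot\rho.$$
The connection $\widehat\nabla$ preserves $K_1$ and the Mukai pairing, so $\widehat\nabla\rho=(iA_1-\frac12df)\otimes\rho$ for a real 1-form $A_1$. The spin lift of a skew-Hermitian endomorphism of $C_\pm$ acts on $\rho$ by half of its trace on $\ell_\pm$, and this computes the curvature $dA_1$. Now insert $\rho$ in \eqref{dirac}, and treat $\J_2$ by changing the sign of $I_-$. With $w_\pm=\frac14(I_\pm W_\pm)^\pm$, we obtain
\begin{equation}\label{mformula}
\begin{aligned}
m_1&=A_1+w_+-w_-,&\qquad dA_1&=-\tfrac12(\ric_++\ric_-),\\
m_2&=A_2+w_++w_-,& dA_2&=-\tfrac12(\ric_+-\ric_-).
\end{aligned}
\end{equation}

For a 1-form $A$ and a vector field $U$ we have
\begin{gather*}
\IP{[A,X^-],Y^+}=-\tfrac12dA(X,Y),\\
\IP{[U^+,X^-],Y^+}=-g(\nabla^+_XU,Y),\qquad \IP{[U^-,X^-],Y^+}=-g(\nabla^-_YU,X).
\end{gather*}
Combining these with \eqref{mformula} and \eqref{ip} gives
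\begin{align*}
4\IP{[m_1,X^-],Y^+}&=\RR(I_-X,Y)-\RR(X,I_+Y),\\
4\IP{[m_2,X^-],Y^+}&=-\RR(I_-X,Y)-\RR(X,I_+Y).
\end{align*}
So $\RR=0$ if and only if $\kappa_1$ and $\kappa_2$ preserve $C_-$, that is, preserve $\J_1\J_2$. As $\kappa_j$ always preserves $\J_j$, the theorem follows.
\end{proof}

\begin{corollary}
On a compact soliton the algebras $\A_1$ and $\A_2$ are formal, and the Kuranishi spaces of $\J_1$ and $\J_2$ are smooth.
\end{corollary}

\section{Deformations of solitons}

In this section we prove the main theorem. We fix a soliton $(\J_1,\J_2,\mu)$ and arrange that $C_\pm$ are the graphs of $\pm g$. Nearby structures are integrable for this same $d_H$, so their torsion stays in the class $[H]$.

An operator $\mathcal L_X+B\wedge$ preserves $C_\pm$ only if $X$ is a Killing field and $B=0$. So $\kappa_1$ and $\kappa_2$ are Lie derivatives along Killing fields, which by \eqref{mformula} are $\frac14(I_+W_+\mp I_-W_-)$. They commute, because $\kappa_2$ preserves the pair $(\J_1,\mu)$ which determines $\kappa_1$. The closure of the group of isometries which they generate is therefore a torus $\T$. It preserves all the structure. In this section \emph{invariant} means $\T$-invariant, and we put
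$$\V=(\Hh_1^2\oplus\Hh_2^{1,1})^{\T}\cong H^2(L_1)^\T\oplus H^{1,1}(L_2)^\T.$$

Consider nearby triples consisting of an almost \gk\ pair and a volume form. Each is obtained in a unique way by applying $e^c$ to $(\J_1,\J_2)$ and multiplying $\mu$ by $e^{2\phi}$. Here $\phi$ is a real function modulo constants, and $c$ is a small real section of $\wedge^2E$ with no component in $\ell_+\otimes\bar\ell_+$ or $\ell_-\otimes\bar\ell_-$. We use $s=(c,\phi)$ as a coordinate. Let $\e_j$ be the component of $c$ in $\wedge^2\overline L_j$. Then $c$ is the sum of $\e_1+\e_2^{1,1}$ and its conjugate, and $c\cdot\mathbf 1_j=\e_j$. We regard $(h,k)\in\V$ as the element with $\e_1=h$, $\e_2^{1,1}=k$ and $\phi=0$.

\begin{lemma}\label{family}
There is a smooth family of solitons $s(t)=t+O(|t|^2)$, defined for small $t\in\V$. All its members have modular symmetries $\kappa_1$ and $\kappa_2$.
\end{lemma}

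\begin{proof}
Let $t=(h,k)$. Theorem \ref{btt} gives an invariant $\psi_1=e^\e\cdot\mathbf 1_1$ with $D_1\psi_1=0$. It defines an integrable structure $\J_1'$ and a volume form $\mu'=|(\psi_1,\bar\psi_1)|$. By the inverse function theorem in each fibre, we can write
$$\psi_1=e^ue^{\eta+\bar\eta}\cdot\mathbf 1_1$$
with an invariant complex function $u=O(|h|^2)$ and an invariant $\eta=h+O(|h|^2)$ in $\A_1^2$.

For small invariant $\beta\in\A_2^{1,1}$ put
$$\sigma=e^{\eta+\bar\eta}e^{\beta+\bar\beta},\qquad \psi_2=e^{\re u}\sigma\cdot\mathbf 1_2.$$
The element $\beta+\bar\beta$ lies in $\overline L_1\otimes L_1$, so it commutes with $\J_1$. Hence $\sigma$ takes $(\J_1,\J_2)$ to an almost \gk\ pair $(\J_1',\J_2')$. The second structure is defined by $\psi_2$, and $|(\psi_2,\bar\psi_2)|=\mu'$. We will choose $\beta$ so that $\gamma=D_2\psi_2$ vanishes.

Consider first the equation $(D_2^*\gamma)^{1,1}=0$. Its left side is invariant and orthogonal to $\Hh_2$. At $h=0$, $\beta=0$ it vanishes, and its derivative in $\beta$ is $(D_2^*D_2\beta)^{1,1}=\Delta\beta$. So the implicit function theorem gives a unique small invariant solution $\beta\in C^{2,\alpha}$ with harmonic part $k$. By elliptic regularity it is smooth, jointly in the point of $M$ and in $t$.

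We claim that then $\gamma=0$. By Lemma \ref{four}, $\sigma^{-1}\gamma$ has components only in bidegrees with $p+q\in\{1,3\}$. The spinor $\psi_2$ has degree $n$ for $\J_1'$, which is integrable, so $\gamma$ has degrees $n\pm1$. Thus $p-q=\pm1$, and $(\sigma^{-1}\gamma)''=0$. It follows that $\gamma''=N\gamma'$ for a bundle map $N$ which tends to zero in $C^1$ with $t$. Lemma \ref{estimate} gives $\|\gamma'\|_1\le C\|N\gamma'\|_1$, and the claim follows.

By Lemma \ref{closed}, $(\J_1',\J_2')$ is \gk, and its modular symmetries for $\mu'$ are $\kappa_1$ and $\kappa_2$. These preserve it, since the construction is invariant. So it is a soliton by Theorem \ref{soliton}.

It remains to check that the derivative $\dot\beta$ at the origin in the direction $(h,k)$ is $k$. We have
$$\dot\psi_2=h^{2,0}+\dot\beta+\overline{h^{0,2}},\qquad D_2\dot\psi_2=0.$$
On $\A_1^{\bullet,0}=\A_2^{\bullet,0}$ the two operators $\delta_+$ agree, and on $\A_2^{0,\bullet}=\overline{\A_1^{0,\bullet}}$ the two operators $\delta_-$ are conjugate. So, in $\A_2$, the first term is killed by $\Delta_+$ and the last by $\Delta_-$. Being invariant, both are harmonic. Hence $D_2\dot\beta=0$. As $\dot\beta$ has pure bidegree, it is harmonic, and so equals $k$.
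\end{proof}

\subsection{Infinitesimal deformations}

Let $\Z$ be the space of \emph{infinitesimal deformations}, that is, of all $s$ solving the linearizations of \eqref{integrable} and of $\RR=0$. No invariance is assumed. For a real section $v$ of $E$, let $Pv\in\Z$ be the variation produced by $\LL_v$. The operator $P$ vanishes on closed 1-forms.

Let $\lambda_j$ be the component of $v$ in $\overline L_j$. Then $\LL_v\rho_j=(D_j\lambda_j+2i\IP{m_j,v})\cdot\rho_j$ for a unit section $\rho_j$. So the components of $Pv$ are
\begin{equation}\label{gauge}
\e_j=\delta\lambda_j,\qquad \phi=\re\del\lambda_j.
\end{equation}
Take in particular $v=\J_1du$, with $u$ a real invariant function. Then $\lambda_1=-i\delta u$ in $\A_1$ and $\lambda_2=i(\delta_--\delta_+)u$ in $\A_2$. Hence $P(\J_1du)$ has
\begin{equation}\label{ham}
\e_1=0,\qquad \e_2=2i\delta_+\delta_-u,\qquad \phi=0.
\end{equation}
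The same holds with the indices exchanged.

For $v=X+\xi$, the element $Pv$ determines $\mathcal L_Xg$ and $d\xi-i_XH$. So $\Box v=P^*Pv+dd^*\xi$ is elliptic, where adjoints are taken using $g$ and $\mu$. The two terms in $\Box v$ are orthogonal. It follows that every $s$ is the sum of an element of $\im P$ and an element of $\ker P^*$.

\begin{lemma}\label{tangent}
We have $\Z=\V\oplus\im P$.
\end{lemma}

\begin{proof}
Lemma \ref{family} gives $\V\subset\Z$. If $(h,k)=Pv$, then $h$ is harmonic and exact by \eqref{gauge}, so $h=0$. For the same reason $k=0$. So the sum is direct.

Let $s\in\Z$. The path $\tau\mapsto\tau s$ satisfies \eqref{integrable} and $\RR=0$ modulo $\tau^2$. The proofs of \eqref{square} and Theorem \ref{soliton} are local computations using only these equations and their derivatives, so their conclusions hold modulo $\tau^2$. Differentiating \eqref{modular}, and the statement that the modular symmetries preserve the triple, we find global real sections $\dot m_j$ with
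\begin{equation}\label{linear}
D_j(\phi+\e_j)=i\,\dot m_j\cdot\mathbf 1_j,\qquad \kappa_js+P\dot m_j=0.
\end{equation}
In particular $\delta\e_j=0$.

We will use the following consequence.
\begin{quote}
$(*)$\quad If $s\in\Z$ is invariant and $D_j(\phi+\e_j)=\delta w$ for an invariant function $w$, then $u=\re w$ is constant.
\end{quote}
Indeed, \eqref{linear} gives $\dot m_j=\J_jdu+d\,\im w$ and $P\dot m_j=0$. By \eqref{ham}, $\delta_+\delta_-u=0$ in the algebra of the other structure. Applying $\delta_-^*\delta_+^*$ gives $\Delta^2u=0$, so $u$ is constant.

We now reduce $s$ to zero modulo $\V\oplus\im P$. We may assume $P^*s=0$. Then $\kappa_js$ lies in $\ker P^*$ and, by \eqref{linear}, in $\im P$. So $\kappa_js=0$ and $s$ is invariant. All further modifications will preserve invariance.

Write $\e_1=h+\delta\lambda$, with $h$ harmonic and $h,\lambda$ invariant. Subtracting $(h,0)\in\V$ and $P(\lambda+\bar\lambda)$, we may assume $\e_1=0$. Then $(*)$ with $j=1$ shows that $\phi$ is constant, so we can take $\phi=0$.

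Now $\e_2$ is closed and of bidegree $(1,1)$. By Lemma \ref{hodge}, $\e_2=k+\delta_+\delta_-z$, with $k$ harmonic and $k,z$ invariant. Subtracting $(0,k)$ and using \eqref{ham}, we may assume that $k=0$, that $z$ is real and that $\int z\mu=0$. By Lemma \ref{hodge},
$$D_2\e_2=(\delta_-^*-\delta_+^*)\delta_+\delta_-z=-\tfrac12\delta\Delta z.$$
So $\re\Delta z$ is constant by $(*)$, and $\|\delta z\|^2=\int z\,(\re\Delta z)\,\mu=0$. Hence $s=0$.
\end{proof}

\subsection{The local moduli space}

Two solitons are \emph{equivalent} if they differ by an inner symmetry. As for Einstein metrics \cite{Ko}, the \emph{local moduli space} is the germ at the origin of the set of solitons in the slice $P^*s=0$.

\begin{theorem}\label{main}
Let $(\J_1,\J_2,\mu)$ be a \gk--Ricci soliton on a compact manifold $(M,H)$.
\begin{enumerate}
\item Every infinitesimal deformation is tangent to a smooth path of solitons.
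\item The local moduli space is a smooth manifold with tangent space
$$\Z/\im P\cong H^2(L_1)^\T\oplus H^{1,1}(L_2)^\T.$$
\item Consider a smooth family of solitons through the given one whose derivative is an isomorphism onto $\Z/\im P$, such as the family of Lemma \ref{family}. Up to equivalence, it parametrizes the local moduli space and contains every soliton sufficiently close to the given one in the $C^\infty$ topology.
\end{enumerate}
\end{theorem}

\begin{proof}
Part 1 follows from Lemmas \ref{family} and \ref{tangent}. For the rest we use the slice argument of Ebin and Koiso \cite{Eb,Ko}.

For small $v=X+\xi$, let $F_\tau(x)=\exp_x(\tau X)$, and let $Y_\tau$ be the vector field generating this isotopy. Put
$$B=d\xi-\int_0^1F_\tau^*(i_{Y_\tau}H)\,d\tau,\qquad \Phi_v=e^B\wedge F_1^*.$$
Then $\Phi_v$ is an inner symmetry, and its derivative at $v=0$ is $\LL_v$. The map
$$(v,s)\longmapsto P^*(\Phi_v s)+dd^*\xi$$
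is $C^1$ from $C^{3,\alpha}\times C^5$ to $C^{1,\alpha}$. Its values are orthogonal to $\ker\Box$, and its derivative in $v$ at the origin is $\Box$. So for small $s$ it has a unique small zero $v\perp\ker\Box$. The two terms are orthogonal, so $P^*(\Phi_vs)=0$. For smooth $s$, the equation is a second order elliptic system in $v$, so $v$ is smooth and varies smoothly in smooth families. Thus every nearby soliton is equivalent to one in the slice which is small in $C^{2,\alpha}$.

The solitons in the slice are the zeros of a second order operator $\mathcal F$, which consists of $\RR$ and the 1-jets of the equations \eqref{integrable} and $P^*s=0$. We claim that its linearization $\mathcal F'$ has injective symbol. Fix a unit covector $\zeta$, and let $(\dot g,\dot b,\dot f,\dot I_\pm)$ be in the kernel of the symbols of $\RR$ and \eqref{integrable}. After subtracting an element in the image of the symbol of $P$, we may assume $\dot g(\zeta^\sharp,\cdot)=\dot b(\zeta^\sharp,\cdot)=0$. The symmetric and skew parts of the symbol of $\RR$ then give
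$$\dot g+(\mathrm{tr}\,\dot g-2\dot f)\,\zeta\otimes\zeta=0,\qquad \dot b=0.$$
Contracting with $\zeta$ shows that $\dot g=0$ and $\dot f=0$. The symbol of $\nabla^\pm I_\pm$ then gives $\dot I_\pm=0$. So the original element lies in the image of the symbol of $P$, on which the symbol of $P^*$ is injective. This proves the claim.

Let $\Pi$ be the orthogonal projection onto $\ker\mathcal F'=\Z\cap\ker P^*\cong\Z/\im P$. By the claim, we have the Schauder estimate
$$\|s\|_{C^{2,\alpha}}\le C\big(\|\mathcal F's\|_{C^\alpha}+\|\Pi s\|\big).$$
Since $\mathcal F$ is $C^1$ from $C^{2,\alpha}$ to $C^\alpha$, applying this to the difference of two small zeros of $\mathcal F$ shows that they coincide if they have the same image under $\Pi$.

Now take a family as in 3 and move it into the slice. Its composition with $\Pi$ has invertible derivative, so it is a local diffeomorphism onto $\ker\mathcal F'$. Hence the family is embedded near the origin and contains all small zeros of $\mathcal F$. Together with Lemma \ref{tangent}, this proves 2 and 3.
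\end{proof}

Let $H_j$ be the cohomology of $D_j$ on invariant twisted forms. Since $\{D_j,D_j^*\}=2\Delta$, it is isomorphic to $\Hh_j^\T$. In the proof of Lemma \ref{family}, the derivative of $[\psi_1]$ is $h$ and, when $h=0$, the derivative of $[\psi_2]$ is $k$. So we also have a local Torelli theorem.

\begin{corollary}
Up to equivalence, all solitons near a given compact one have the same modular symmetries. The period map $([\psi_1],[\psi_2])$ immerses the local moduli space in $\mathbb P(H_1)\times\mathbb P(H_2)$.
\end{corollary}

\section{Compact Lie groups}

In this section we apply Theorem \ref{main} to a compact simply connected Lie group $G$ of rank $2r>0$.

Give $G$ a bi-invariant metric, and let $H$ be the 3-form for which left invariant fields are $\nabla^+$-parallel and right invariant fields are $\nabla^-$-parallel. Choose a maximal abelian subalgebra $\mathfrak t$, a set of positive roots and an orthogonal complex structure on $\mathfrak t$. These define a left invariant complex structure $I_+$ and a right invariant one $I_-$, which form a \gk\ structure \cite{GuK}. The connections $\nabla^\pm$ are flat, so this is a soliton with $f=0$. We call it the \emph{standard} soliton.

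Let $\ka_+$ be the space of sections $U^+$, where $U$ is the left invariant extension of an element of $\mathfrak t$. Define $\ka_-$ in the same way from the sections $U^-$ with $U$ right invariant. Since $U$ is parallel, $\LL_{U^\pm}=\mathcal L_U$. So $\ka=\ka_+\oplus\ka_-$ acts by infinitesimal translations, which preserve the soliton and every element of $\ka$. The pairing on $\ka$ is constant, of signature $(2r,2r)$. Hence the connected group $SO_0(\ka)$ acts on each fibre of $E$, trivially on the orthogonal complement of $\ka$, and its spin cover acts on forms.

Choose $\widehat\nabla$-parallel unit sections $\rho_j$ of $K_j$. By \eqref{mformula},
$$m_1=m_+-m_-,\qquad m_2=m_++m_-,\qquad m_\pm=\tfrac14(I_\pm\theta_\pm^\sharp)^\pm.$$
At the identity, $I_\pm\theta_\pm^\sharp$ is a nonzero multiple of $\sum[X_a,I_\pm X_a]$, and so of the vector in $\mathfrak t$ dual to the sum of the positive roots. Thus $m_\pm$ is a nonzero element of $\ka_\pm$.

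\begin{lemma}\label{group}
For the standard soliton, $\Hh_j=\wedge^\bullet(\ka_\C\cap\overline L_j)$.
\end{lemma}

\begin{proof}
For $x\in\ka$, the operator $\{D_j,x\cdot\}=\LL_x-2i\IP{m_j,x}$ commutes with the Clifford action of $\ka$. It multiplies $\rho_j$ by a constant, because $\LL_x\rho_j$ is a parallel section of $K_j$. The constant is zero, since $D_j(x\cdot\mathbf 1_j)$ is orthogonal to $\mathbf 1_j$. By induction, $D_j(x_1\cdots x_k\cdot\mathbf 1_j)=0$ for all $x_1,\dots,x_k\in\ka$. So $D_j$ vanishes on the bigraded space $\wedge^\bullet(\ka_\C\cap\overline L_j)$, which therefore consists of harmonic elements.

For the converse we use that $\dim H^{0,p}(G,I_\pm)=\binom rp$; see \cite{Pi}. The complex $(\A_j^{\bullet,0},\delta_+)$ is the conjugate of a Dolbeault complex, so the kernel of $\Delta_+$ on it is generated by $(\ka_+)_\C\cap\overline L_j$. Left invariant sections of $C_+$ commute with right invariant sections of $C_-$. Hence, in a right invariant unitary frame of $\A_j^{0,\bullet}$, the operator $\Delta_+$ acts only on the coefficients. So a harmonic element has constant coefficients in the invariant frames, and its factors from $C_+$ come from $\ka_+$. The same argument with $\Delta_-$ shows that its factors from $C_-$ come from $\ka_-$.
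\end{proof}

The metrics in the next theorem are the $O(d,d)$ deformations of Wess--Zumino--Witten models found by Hassan and Sen \cite{HS}. The new statements are 2 and 3.

\begin{theorem}\label{lie}
Let $G$ be as above.
\begin{enumerate}
\item Every $\sigma\in SO_0(\ka)$ takes the standard soliton to a soliton with the same volume form $\mu$.
\item Every soliton near the standard one is equivalent to one of these. The local moduli space is the germ of $SO_0(2r,2r)/(U(r)\times U(r))$ at the base point.
\item The soliton given by $\sigma$ has $\ric_+=0$ if and only if $m_+\in\sigma\ka_+$. It has $\ric_-=0$ if and only if $m_-\in\sigma\ka_-$.
\end{enumerate}
\end{theorem}

\begin{proof}
Lift $\sigma$ to the spin group. The spinors $\sigma\cdot\mathbf 1_j$ are $D_j$-closed by Lemma \ref{group}. They define the volume form $\mu$ and are invariant under $\kappa_1$ and $\kappa_2$. So 1 follows from Lemma \ref{closed} and Theorem \ref{soliton}.

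The stabilizer of the standard soliton is $U(r)\times U(r)$. By Lemma \ref{group}, $\T$ acts trivially on $\Hh_j$ and the tangent space to the orbit is $\V$. So 2 follows from Theorem \ref{main}.

For 3, the unit sections $\sigma\cdot\rho_j$ satisfy \eqref{modular} with the original $m_j$. Apply \eqref{mformula} to the new soliton, noting that conjugation by a 2-form fixes 1-forms. We find global 1-forms $A_\pm$ such that
$$m_\pm-A_\pm\in\Gamma(\sigma C_\pm),\qquad dA_\pm=\mp\tfrac12\ric_\pm.$$
If $m_+\in\sigma\ka_+$, then $A_+$ lies in $T^*\cap\sigma C_+=0$, so $\ric_+=0$. Conversely, if $\ric_+=0$, then $A_+$ is exact and so vanishes at some point. There $m_+$ lies in $\sigma C_+$, so its component in $\sigma\ka_-$ vanishes. A nonzero element of $\ka$ has no zeros, and hence $m_+\in\sigma\ka_+$. The other sign is treated in the same way.
\end{proof}

Since $\dim\ka_+\ge2$, there is a nonzero $x\in\ka_+$ orthogonal to $m_+$. Let $\sigma$ be a nontrivial hyperbolic rotation in the plane spanned by $x$ and $m_-$. It fixes $m_+$, while $\sigma^{-1}m_-$ has a nonzero component along $x$. This answers the question of \cite{Br}.

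\begin{corollary}
Every compact simply connected Lie group of positive even rank carries \gk\ structures, arbitrarily close to the standard one, for which one Bismut Ricci form vanishes and the other does not.
\end{corollary}

The smallest case is $S^3\times S^3$. There, deformations of the Bismut flat Hermitian structure through pluriclosed structures with vanishing Bismut Ricci form have been constructed by Podest\`a and Raffero \cite{PR}.

\end{document}
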